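\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bb}{\mathbf{b}}

\begin{document}

\title{\bf Regularity of the free boundary for the $p$-Laplacian evolution equation, with or without critical gradient absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider nonnegative, compactly supported solutions of
$$
\partial_t u-\Delta_p u+\kappa|\nabla u|^{p-1}=0,\qquad p>2,\quad \kappa\ge0,
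$$
in any space dimension $N$, with no symmetry or non-degeneracy assumption on the initial data. We prove that the free boundary is a $C^\infty$ hypersurface moving by Darcy's law as soon as the positivity set covers a ball containing the initial support. We also describe it before that time. Outside the initial support its speed is locally bounded away from zero, so that it is a locally Lipschitz graph $t=T(x)$, and it is $C^\infty$ off a closed set of Hausdorff dimension at most $N-\e_{N,p}$. The proofs rest on a Bernstein-type argument comparing $|\nabla u|$ with $\partial_t u$, and on the classification of certain blow-up limits as traveling waves.
\end{abstract}

\section{Introduction and main results}\label{sec.intro}

The subject of this paper is the free boundary of the Cauchy problem
\begin{equation}\label{eq}
\partial_t u-\Delta_p u+\kappa|\nabla u|^{p-1}=0\quad\mbox{in }(0,\infty)\times\RR^N,\qquad u(0)=u_0,
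\end{equation}
where $\Delta_pu={\rm div}(|\nabla u|^{p-2}\nabla u)$, $p>2$, $N\ge1$, and
\begin{equation}\label{data}
u_0\in W^{1,\infty}(\RR^N),\qquad u_0\ge0,\qquad u_0\not\equiv0,\qquad \supp u_0\subset\overline{B}(0,R_0).
\end{equation}
By scaling we may suppose that $\kappa\in[0,1]$. The choice $\kappa=0$ gives the $p$-Laplacian evolution equation, and $\kappa=1$ gives the equation with critical gradient absorption.

The exponent $p-1$ is a threshold for propagation. With an absorption $|\nabla u|^q$ and $1<q<p-1$, the support stays in a fixed ball \cite{BL08,LV07}. For $q=p-1$, Iagar, Lauren\c cot and V\'azquez \cite{ILV} proved that it invades $\RR^N$, that it is close to a ball of radius $(\log t)/(p-2)$, and that the solution approaches a sandpile profile. These results locate the free boundary. They do not say whether it is a hypersurface, whether it can stop once it has started, or in which sense it obeys an equation of motion. For $N\ge2$, the earlier work on such questions that we know of falls into three groups.

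\noindent (i) For the porous medium equation, H\"older continuity of the free boundary was proved in \cite{CF80}. Under suitable assumptions on the data it is Lipschitz \cite{CVW}, $C^{1,\alpha}$ \cite{CW90} and $C^\infty$ \cite{Koch} for large times. Kienzler, Koch and V\'azquez \cite{KKV} showed that flat fronts are smooth, and deduced eventual smoothness for all compactly supported data. See also the recent preprint \cite{LWZ} on that equation.

\noindent (ii) For \eqref{eq} with $\kappa=0$, H\"older continuity and large-time Lipschitz continuity are due to Zhao and Yuan \cite{ZY92} and Choe and Kim \cite{CK95}. Ko \cite{Ko} obtained $C^{1,\alpha}$ regularity for large times and non-degenerate data. Daskalopoulos and Hamilton \cite{DH98} obtained $C^\infty$ regularity for a short time and regular, non-degenerate data. Singularities do occur when holes in the support are filled \cite{GV97}.

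\noindent (iii) For $\kappa>0$ we are not aware of any regularity result for the free boundary of non-radial solutions.

We develop here a regularity theory which covers all $\kappa\ge0$, all data \eqref{data} and all times.

\subsection{Basic bounds}

\begin{proposition}\label{pr.basic}
Problem \eqref{eq}--\eqref{data} has a unique nonnegative solution $u$. It is a weak solution, $u$ and $\nabla u$ are bounded, and its support is bounded on bounded time intervals. Moreover,
\begin{equation}\label{BC}
0\le u+(p-2)t\,\partial_tu\le\|u_0\|_\infty ,
\end{equation}
and the positivity sets $\cP(t):=\{x: u(t,x)>0\}$ increase with $t$ and exhaust $\RR^N$.
\end{proposition}

We refer to \cite{DB93} for $\kappa=0$, and to \cite{BL08} and \cite[Proposition~2.1]{ILV} for $\kappa>0$. Estimate \eqref{BC} is the homogeneity estimate of B\'enilan and Crandall \cite{BC81}: for $\lambda>1$, comparison gives $u(t)\le\lambda u(\lambda^{p-2}t)\le u(t)+(\lambda-1)\|u_0\|_\infty$.

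We introduce the \emph{pressure} and the \emph{arrival time}
$$
v:=\frac{u^\mu}{\mu},\quad \mu:=\frac{p-2}{p-1},\qquad\qquad T(x):=\inf\{t>0:\ u(t,x)>0\}<\infty,
$$
and we put $\Omega_0:=\RR^N\setminus\supp u_0$. For $t>0$ we have $u(t,x)>0$ if and only if $t>T(x)$. A point $x_0\in\Omega_0$ is called \emph{regular} if the following holds near $(T(x_0),x_0)$: the function $T$ is $C^\infty$, the pressure is $C^\infty$ in $\{t\ge T(x)\}$, and Darcy's law
\begin{equation}\label{darcy}
|\nabla T|\,|\nabla v|^{p-1}=1
\end{equation}
is satisfied on the free boundary $\{t=T(x)\}$. The remaining points of $\Omega_0$ form the \emph{singular set} $\Sigma$, which is closed in $\Omega_0$.

\subsection{Main results}

\noindent\textbf{Regularity for large times.} Our first result says that all singularities disappear at an explicit time.

\begin{theorem}\label{th.large}
Let $u$ be the solution of \eqref{eq}--\eqref{data} and let
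$$
t_*:=\inf\{t>0:\ \overline B(0,R_0)\subset\cP(t)\}<\infty .
$$
Every point $x$ with $T(x)>t_*$ is regular. In particular, there is a function $R\in C^\infty((t_*,\infty)\times\mathbb{S}^{N-1})$, with $\partial_tR>0$, such that
$$
\cP(t)=\{r\omega:\ \omega\in\mathbb{S}^{N-1},\ 0\le r<R(t,\omega)\},\qquad t>t_*.
$$
\end{theorem}

Thus the logarithmically expanding front found in \cite{ILV} is eventually a classical one. For $\kappa=0$, the theorem upgrades the large-time results in (ii) to $C^\infty$ and needs no non-degeneracy of the data.

\medskip

\noindent\textbf{Propagation of the positivity set.} Before $t_*$ the geometry of $\cP(t)$ is arbitrary, and the reflection arguments behind the large-time results give no information inside the convex hull of $\supp u_0$. Nevertheless, the front never slows down to zero speed in $\Omega_0$.

\begin{theorem}\label{th.lip}
For every compact set $F\subset\Omega_0$ and every $t_1>0$ there are $\theta>0$ and $K>0$ such that
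$$
\theta|\nabla u|\le\partial_tu+Ku\qquad\mbox{in }(0,t_1)\times F.
$$
The arrival time $T$ is locally Lipschitz continuous in $\Omega_0$.
\end{theorem}

Lipschitz regularity is optimal. If $u_0$ consists of two distant copies of a radial bump, the two fronts are smooth until they meet, and $T$ has a corner at the first point of contact.

\medskip

\noindent\textbf{The singular set.} By \eqref{darcy}, every local maximum of $T$ in $\Omega_0$ is singular. The set $\Sigma$ is, however, always small.

\begin{theorem}\label{th.partial}
There is $\e_{N,p}>0$, depending only on $N$ and $p$, such that the Hausdorff dimension of $\Sigma$ is at most $N-\e_{N,p}$.
\end{theorem}

By the coarea formula and Eilenberg's inequality, it follows that for almost every $t$ the set $\partial\cP(t)\cap\Omega_0$ has locally finite $\mathcal H^{N-1}$ measure and is smooth outside a relatively closed set of dimension at most $N-1-\e_{N,p}$ (empty if $N=1$). We do not determine the optimal value of $\e_{N,p}$. Nor do we treat the part of the free boundary which waits on $\supp u_0$.

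\medskip

\noindent\textbf{Two maximum principles.} Both act on the linearized equation, of which $\partial_tu$ is a solution and $|\nabla u|$ a subsolution. They are applied only where $\nabla u\ne0$, so no regularization is needed. The first one, in Section~\ref{sec.prop}, gives Theorem~\ref{th.lip}. The difficulty is that the linearized operator has a drift containing $D^2u$. Its tangential part is absorbed by Bernstein's term, and its normal part is, up to a small error, a multiple of the speed of the level sets, which is small exactly where the estimate could fail. The second one, in Section~\ref{sec.large}, shows that a lower bound on this speed can be improved unless the solution is a traveling wave. In between, we prove that flat fronts are smooth (Section~\ref{sec.flat}) and that they occur at many scales (Section~\ref{sec.sing}).

Several ideas are borrowed. The localization in Section~\ref{sec.prop} resembles Caffarelli's monotonicity lemma for the obstacle problem \cite{C98}. Section~\ref{sec.flat} follows the compactness methods of Savin \cite{S07} and De Silva \cite{DS11}, and its result is the analogue of \cite{KKV}. The dimension estimate uses mean porosity, as in \cite{KR97}. In Section~\ref{sec.large}, the comparison with dilations comes from \cite{CVW}, and the improvement of a cone of monotonicity goes back to \cite{C87,CW90}.

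\section{Scaling variables and basic tools}\label{sec.tools}

From now on, a \emph{solution} in an open set is a nonnegative continuous weak solution of the equation in \eqref{eq}, for some $\kappa\in[0,1]$. It is \emph{entire} if $\kappa=0$ and it is defined in $\RR\times\RR^N$. We write $B_r=B(0,r)$. The pressure satisfies
\begin{equation}\label{press}
\partial_tv=\mu v\left(\Delta_pv-\kappa|\nabla v|^{p-1}\right)+|\nabla v|^p\quad\mbox{in }\{v>0\}.
\end{equation}
For $\kappa=0$ there are the \emph{planar waves} $v=\lambda(\lambda^{p-1}t+e\cdot x+a)_+$, with $\lambda>0$, $|e|=1$, $a\in\RR$. If $u$ is a solution, then so is
\begin{equation}\label{scale}
\tilde u(t,x)=(s/r^p)^{1/(p-2)}\,u(t_0+st,x_0+rx),
\end{equation}
with $\kappa$ replaced by $\kappa r$. When $s=r$ we have $\tilde v=v(t_0+rt,x_0+rx)/r$, and we speak of a \emph{dilation}.

\subsection{Known estimates}

\noindent\textbf{Interior regularity.} The gradient of a solution is locally H\"older continuous. The estimates in a cylinder depend only on $N$, $p$ and $\sup u$, and hold up to its top \cite{DBF85}, \cite[Chapters~VIII--IX]{DB93}. Hence locally bounded families of solutions are compact for the locally uniform convergence of $u$ and $\nabla u$. By Schauder theory, solutions are smooth where $\nabla u\neq0$, and the convergence is smooth where the limit has a non-zero gradient.

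\medskip

\noindent\textbf{Comparison.} Weak sub- and supersolutions $u_1,u_2$ with bounded gradients obey the comparison principle in bounded cylinders. Indeed, with $\mathsf a=(|\nabla u_1|+|\nabla u_2|)^{p-2}$, testing with $f=(u_1-u_2)_+$ gives
$$
\frac{d}{dt}\int f^2\le-c\int\mathsf a|\nabla f|^2+C\int\mathsf a|\nabla f|f\le C\|\mathsf a\|_\infty\int f^2 .
$$
If a smooth function $\phi$ is a sub- or supersolution of \eqref{press} in $\{\phi>0\}$, then $(\mu\phi_+)^{1/\mu}$ is a weak sub- or supersolution, since its flux is Lipschitz and vanishes on $\{\phi=0\}$.

\medskip

\noindent\textbf{Harnack inequality.} We use the following consequence of the intrinsic Harnack inequality of DiBenedetto, Gianazza and Vespri \cite{DGV08,DGV12}. There are $c_H,\rho_0>0$, depending on $N$ and $p$, with this property: if $u$ solves \eqref{eq}, $u(t,x)>0$, $\rho\le\rho_0$ and $s=c_Hu(t,x)^{2-p}\rho^p<4^{-p}t$, then $u(t+s,\cdot)>0$ in $\overline B(x,\rho)$. (The alternative that $u(t,x)$ be small, which these references allow when lower order terms are present, is removed by \eqref{scale} with $r=1$.) Since positivity sets increase, we deduce that
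\begin{equation}\label{harnack}
u(t+s,y)=0\quad\Longrightarrow\quad s\,u(t,x)^{p-2}\le c_H|x-y|^p
\end{equation}
whenever $|x-y|\le\rho_0$ and $0<s<4^{-p}t$.

\begin{lemma}\label{le.dead}
There is $c_0=c_0(N,p)>0$ such that the following holds. If $u\le M$ is a solution in a neighbourhood of $[0,s]\times\overline B_r$, $u(0,\cdot)=0$ in $B_r$, and $s\le c_0r^pM^{2-p}$, then $u=0$ in $[0,s]\times B_{r/2}$.
\end{lemma}

\noindent\textbf{Proof.} The function $\zeta=(|x|-r/2)_+^{p/(p-2)}$ satisfies $\Delta_p\zeta\le C\zeta$. We compare $u$ with $a(t)\zeta$, where $a'=Ca^{p-1}$ and $a(0)=M(r/2)^{-p/(p-2)}$. This supersolution exists for a time proportional to $r^pM^{2-p}$. \qed

\subsection{The linearized operator}

In the open set $\{\nabla u\ne0\}$ we put
$$
w=|\nabla u|,\qquad \nu=\frac{\nabla u}{w},\qquad H=(I-\nu\otimes\nu)D^2u,\qquad A=w^{p-2}\big(I+(p-2)\nu\otimes\nu\big).
$$
Then $\nabla\nu=H/w$ and
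\begin{equation}\label{split}
\Delta_pu=\tr(AD^2u)=w^{p-2}\big(\tr H+(p-1)\,\nu\cdot\nabla w\big).
\end{equation}
The linearization of the equation at $u$ is
$$
\cL\psi:=\partial_t\psi-\tr(AD^2\psi)-\bb\cdot\nabla\psi,
$$
where $\bb$ is the gradient of $\tr(AD^2u)-\kappa w^{p-1}$ with respect to the variable $\nabla u$. We compute its normal component by homogeneity and use the equation to eliminate $\Delta_pu$. This gives
\begin{equation}\label{drift}
\bb=\Big((p-2)\frac{\partial_tu}{w}-\kappa w^{p-2}\Big)\nu+2(p-2)w^{p-3}H\nu .
\end{equation}
The first derivatives of $u$ are annihilated by $\cL$, and $D^2w=\sum_k\nu_kD^2\partial_ku+H^TH/w$. Together with \eqref{drift}, this yields
\begin{equation}\label{lin}
\cL\,\partial_tu=0,\qquad \cL u=-(p-2)\partial_tu,\qquad \cL w\le-w^{p-3}|H|^2 .
\end{equation}
For a function $g$ of $u$ we get $\cL g(u)=-(p-2)g'(u)\partial_tu-(p-1)g''(u)w^p$. With $\gamma:=1/(p-1)$ we have $w=u^\gamma|\nabla v|$ and $\partial_tu=u^\gamma\partial_tv$, so that
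\begin{equation}\label{lin2}
\cL u^\gamma=\mu\,u^{2\gamma-1}\big(|\nabla v|^p-\partial_tv\big),\qquad \cL v=|\nabla v|^p-(p-2)\partial_tv .
\end{equation}

\section{Propagation of the positivity set}\label{sec.prop}

\subsection{A lower bound for the speed}

The next lemma is local. Its constants depend only on an upper bound for the solution, which will be essential in Section~\ref{sec.sing}.

\begin{lemma}\label{le.speed}
Let $u$ be a solution in $(-1,1)\times B_4$ such that
$$
u=0\ \mbox{ for }t\le0,\qquad u\le M,\qquad \partial_tu\ge-Mu .
$$
Put $K=M+1$. There is $\theta\in(0,1)$, depending only on $N$, $p$ and $M$, such that
\begin{equation}\label{speed}
\theta|\nabla u|\le\partial_tu+Ku\qquad\mbox{in }(-1,1)\times B_1,
\end{equation}
and such that $v(t+s,x)\ge\theta s$ whenever $x\in B_{1/2}$, $v(t,x)>0$ and $0<s<1-t$.
\end{lemma}

\noindent\textbf{Proof.} \textbf{Step 1. The barrier.} Fix an integer $k\ge3$ with $2/k\le p-2$, and let $\delta>0$ be small. The gradient $\nabla u$ has a modulus of continuity depending only on $N,p,M$, and $u\geq 0$. Moving a short distance against the gradient, we find that
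\begin{equation}\label{interp}
w\le\delta+C_\delta u\qquad\mbox{in }[0,1)\times\overline B_3 .
\end{equation}
In $\{w>0\}$, the function $\Psi=\partial_tu+Ku$ satisfies $\Psi\ge u$ and $|\partial_tu|\le K\Psi$. By \eqref{lin}, $\cL\Psi\ge-(p-2)K^2\Psi$. We set
$$
\psi=\Lambda e^{(1+(p-2)K^2)t}\,\Psi,\qquad \Lambda=\max\{2C_\delta,\,2(p-2)K\},
$$
so that $\cL\psi\ge\psi$ and $\psi\geq\Lambda\Psi$ for $t\ge0$. We also set
$$
Z=\delta e^t\xi^k,\qquad \xi=(|x|-2+t)_+ .
$$
For $0\le t<1$ we have $Z=0$ in $B_1$, $Z\ge\delta$ on $\partial B_3$, and $\partial_tZ=Z+|\nabla Z|$.

\medskip

\noindent\textbf{Step 2. The maximum principle.} We claim that $\Phi:=w-\psi-Z\le0$ at all points of $[0,1)\times\overline B_3$ where $w>0$. Otherwise $e^{-t}\Phi$ has a positive supremum for $t\le t_1$, for some $t_1<1$. Since $\Phi\le w$, the supremum is attained at a point where $w>0$. This point is not at $t=0$, where $w=0$. By \eqref{interp} it is not on $\partial B_3$. Therefore $\cL\Phi\ge\Phi$ at this point, and hence
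\begin{equation}\label{contact}
w+|\nabla Z|\le\cL w+\tr(AD^2Z)+\bb\cdot\nabla Z .
\end{equation}
At the same point $w>\psi+Z$, which has three consequences:
$$
w\le2\delta,\qquad (p-2)\frac{|\partial_tu|}{w}\le\frac12,\qquad \delta\xi^k\le w .
$$
The first one follows from $w>2C_\delta u$ and \eqref{interp}. If $(2\delta)^{p-2}\le1/2$, then \eqref{drift} gives $|\bb\cdot\nu|\le1$, so the normal part of the drift in \eqref{contact} is absorbed by the left-hand side. For the tangential part we use \eqref{lin}:
$$
\cL w+2(p-2)w^{p-3}|H|\,|\nabla Z|\le(p-2)^2w^{p-3}|\nabla Z|^2 .
$$
We are left with
$$
w\le Cw^{p-2}\delta\xi^{k-2}+Cw^{p-3}\delta^2\xi^{2k-2}\le Cw^{p-1-2/k}\delta^{2/k}\le C\delta^{p-2}w,
$$
where $C$ depends only on $N$ and $p$. This is impossible if $\delta$ is small, and the claim follows.

Since $Z=0$ in $B_1$, inequality \eqref{speed} holds in $\{w>0\}$. As $\partial_tu+Ku$ is a nonnegative measure, it holds in the whole cylinder in the sense of distributions.

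\medskip

\noindent\textbf{Step 3. Growth of the pressure.} By \eqref{speed}, $e^{Kt}u$ is non-decreasing in the directions $(1,e)$ with $|e|\le\theta$. Let $(t,x)$ and $s$ be as in the statement, let $t_0<t$ be the arrival time at $x$, and put $\sigma=(t+s-t_0)/2\in(s/2,1/2)$. Then $u(t_0-\sigma,\cdot)=0$ in $B(x,\theta\sigma)$, and
$$
u\le M':=e^{3K\sigma}u(t+s,x)\quad\mbox{ in }[t_0-\sigma,t_0+\sigma]\times\overline B(x,\theta\sigma).
$$
Since $u(t_0+\sigma,x)>0$, Lemma~\ref{le.dead} forces $2\sigma>c_0(\theta\sigma)^p(M')^{2-p}$. This means $v(t+s,x)\ge c\sigma$, and it only remains to decrease $\theta$. \qed

\subsection{Proof of Theorem~\ref{th.lip}}

Let $\overline B(x_0,4r)\subset\Omega_0$, with $r\le1$. By Lemma~\ref{le.dead}, $u$ vanishes in this ball up to some time $t_0>0$. We map an arbitrary interval $[t_0,t_1]$ onto $[0,1]$ and the ball onto $B_4$ by \eqref{scale}, and extend the solution by zero to negative times. Thanks to \eqref{BC}, Lemma~\ref{le.speed} applies. A covering argument gives the first assertion. The resulting monotonicity of $e^{Kt}u$ shows that $|T(x)-T(y)|\le|x-y|/\theta$ for $x,y$ near $x_0$, once $t_1>T(x_0)$. \qed

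\begin{remark}\rm
The proof also works with an absorption $|\nabla u|^q$, $q>p-1$. The lower bound in \eqref{BC} persists, $\cL u$ gains the nonnegative term $(q-p+1)w^q$, and the last term of $\bb\cdot\nu$ becomes $(p-2-q)w^{q-1}$. For $1<q<p-1$ the front is stopped, so the threshold of \cite{ILV} is also the threshold for Theorem~\ref{th.lip}.
\end{remark}

We record the information which will be used in blow-up arguments. A solution in a cylinder is \emph{advancing}, with constants $\theta$ and $K$, if for all $s>0$ and all points of the cylinder
\begin{align}
&u(t,x)\le e^{Ks}u(t+s,y)&&\mbox{whenever }|x-y|\le\theta s,\label{A1}\\
&v(t+s,x)\ge\theta s&&\mbox{whenever }v(t,x)>0,\label{A2}\\
&s\,u(t,x)^{p-2}\le c_H|x-y|^p&&\mbox{whenever }u(t+s,y)=0.\label{A3}
\end{align}
By Lemma~\ref{le.speed} and \eqref{harnack}, the solution of \eqref{eq} is advancing near $(T(x_0),x_0)$ for each $x_0\in\Omega_0$. A dilation by $r$ preserves these properties and replaces $K$ by $Kr$. They also pass to locally uniform limits $u_n\to U$. For \eqref{A3}, note that $U(t+s,y)=0$ and \eqref{A2} imply $u_n(t+s-\eta,y)=0$ for each $\eta>0$ and all large $n$.

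\section{Flat free boundaries}\label{sec.flat}

In this section $x=(y,x_N)$, $d=t+x_N$, and $E=\{|t|<1,\ |y|<1,\ |d|<2\}$.

\begin{proposition}\label{pr.flat}
There is $\e_0=\e_0(N,p)>0$ with the following property. Let $v$ be the pressure of a solution in $E$, with $\kappa\le\e_0$ and
$$
(d-\e_0)_+\le v\le(d+\e_0)_+ .
$$
Then the free boundary in $\{|t|<1/2,\ |y|<1/2\}$ is a $C^\infty$ graph, close to $\{d=0\}$ in $C^1$. The pressure is $C^\infty$ up to it, and \eqref{darcy} holds.
\end{proposition}

\noindent\textbf{Proof.} We use $z=v$ as an independent variable. Put
$$
D_r=\{(t,y,z):\ |t|<r,\ |y|<r,\ 0\le z\le r\}.
$$
Let $\mathcal F$ be the family of pressures of solutions in $E$ such that $v=0$ for $d\le-3/2$ and $v>1$ for $d\ge3/2$. For $v\in\mathcal F$ and $(t,y,z)\in D_1$, let $h^+(t,y,z)$ and $h^-(t,y,z)$ be the largest and the smallest value of $d-z$ over the points $(t,y,x_N)\in\overline{\{v>0\}}$ at which $v=z$. The function $h^+$ is upper semicontinuous and $h^-$ is lower semicontinuous. For any function $f$ we write $f_r=f(r\,\cdot)/r$. If $|h^\pm|\le r/4$ in $D_r$, then $v_r\in\mathcal F$, and the corresponding functions are $h_r^\pm$.

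\medskip

\noindent\textbf{Step 1. The equation in the new variables.} Let $\varphi(t,y,z)$ be smooth with $J:=1+\partial_z\varphi>0$, and define $\phi(t,x)$ by $d=\phi+\varphi(t,y,\phi)$. Then $\partial_t\phi=(1-\partial_t\varphi)/J$ and $\nabla\phi=(-\nabla_y\varphi,1)/J$. The left-hand side minus the right-hand side of \eqref{press}, evaluated at $\phi$, equals $-\cN_\kappa(\varphi)/J$, where
$$
\cN_\kappa(\varphi)=\partial_t\varphi-z\tr\big(F_2(\nabla\varphi)D^2\varphi\big)-F_1(\nabla\varphi)-\kappa zF_0(\nabla\varphi).
$$
Here $\nabla$ and $D^2$ refer to $(y,z)$, the $F_i$ are smooth, $F_2(0)=\mu\,{\rm diag}(1,\dots,1,p-1)$, and $F_1=1-J^{1-p}(1+|\nabla_y\varphi|^2)^{p/2}$. We have $\cN_{\kappa r}(\varphi_r)=\cN_\kappa(\varphi)(r\,\cdot)$ and $\cN_0(0)=0$. The linearization of $\cN_0$ at $0$ is
\begin{equation}\label{model}
\cM=\partial_t-z\big(\mu\Delta_y+(p-2)\partial_z^2\big)-(p-1)\partial_z .
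\end{equation}

We claim that \emph{if $h^+-\varphi$ has a local maximum at a point of $\{0\le z<1\}$, then $\cN_\kappa(\varphi)\le0$ there; and if $h^--\varphi$ has a local minimum, then $\cN_\kappa(\varphi)\ge0$ there.}

We may suppose that the extremal value is zero. Let $X_0\in\overline{\{v>0\}}$ be the corresponding point in the variables $X=(t,x)$.

In the first case $\phi_+\le v$ near $X_0$, and $\phi(X_0)=v(X_0)$. This is clear where $v>0$. Where $v=0$, we have $d\le h^+(t,y,0)\le\varphi(t,y,0)$, and so $\phi\le0$. If $\cN_\kappa(\varphi)>0$, then $\phi-\eta|X-X_0|^2+\delta$ is a subsolution of \eqref{press} in a small cylinder centred at $X_0$, for $0<\delta\ll\eta\ll1$. Its positive part lies below $v$ on the parabolic boundary. Comparison gives $v(X_0)\ge\phi(X_0)+\delta$, a contradiction.

In the second case $v\le\phi$ on $\overline{\{v>0\}}$ near $X_0$, with equality at $X_0$. If $\cN_\kappa(\varphi)<0$, we obtain in the same way that $v\le(\phi+\eta|X-X_0|^2-\delta)_+$ near $X_0$. This contradicts $v(X_0)=\phi(X_0)$ when $v(X_0)>0$, and $X_0\in\overline{\{v>0\}}$ when $v(X_0)=0$.

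\medskip

\noindent\textbf{Step 2. Approximation by the linear equation.} Fix $k\ge1$. All polynomials below have degree at most $k$, and $\|P\|$ is the largest modulus of their coefficients. We claim that \emph{for each $\eta>0$ there is $\e_*>0$ such that, if $v\in\mathcal F$ and}
$$
\kappa,\ \e',\ \|P\|\le\e_*,\qquad |\cN_\kappa(P)|\le\e_*\e'\quad\mbox{and}\quad|h^\pm-P|\le\e'\quad\mbox{in }D_1,
$$
\emph{then $|h^\pm-P-\e'g|\le\eta\e'$ in $D_{1/2}$ for some solution $g$ of $\cM g=0$ in $D_1$ with $|g|\le1$.}

Consider a sequence for which $\e_*\to0$, and put $g_n^\pm=(h_n^\pm-P_n)/\e_n'$. Since $h_n^\pm\to0$, the pressures $v_n$ converge to $d$ in $\{0<d<1\}$, and the convergence is locally smooth. Hence, on compact subsets of $\{0<z<1\}$, the functions $h_n^+=h_n^-$ are smooth solutions of $\cN_{\kappa_n}=0$ which tend to zero smoothly. There $g_n^\pm$ solves a linear equation whose coefficients tend to those of $\cM$ and whose right-hand side tends to zero. Along a subsequence, $g_n^\pm\to g$ locally uniformly in $\{0<z<1\}$, with $\cM g=0$ and $|g|\le1$. By Lemma~\ref{le.model}, $g$ is smooth up to $z=0$.

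It remains to show that the convergence is uniform near $z=0$. Given $|t_0|,|y_0|\le1/2$ and a small $\delta>0$, let
\begin{equation}\label{beta}
\beta=|t-t_0|^2+|y-y_0|^2+(2N+1)(\delta-z).
\end{equation}
Then $\cM\beta\ge1$ in the box $\{|t-t_0|^2+|y-y_0|^2\le1/16,\ 0\le z\le\delta\}$. The function $\bar g=g+32\beta+\delta$ satisfies
$$
\cN_{\kappa_n}(P_n+\e_n'\bar g)=\e_n'\big(32\,\cM\beta+o(1)\big)>0
$$
in this box. For large $n$ we have $g_n^+\le\bar g$ on its sides, where $32\beta\ge2$, and on its top $z=\delta$. By Step~1, $g_n^+-\bar g$ has no local maximum elsewhere in the box. Therefore $g_n^+\le g+C\delta$ at the points $(t_0,y_0,z)$ with $z\le\delta$. In the same way $g_n^-\ge g-C\delta$ there, and the claim follows.

\medskip

\noindent\textbf{Step 3. Expansions of all orders.} Let $f(y,z)$ be a polynomial with $\|f\|$ small. There is a unique polynomial $P=P_\kappa[f]$ in $X=(t,y,z)$ with $P(0,\cdot)=f$ and $\cN_\kappa(P)=O(|X|^k)$. Indeed, because of the factor $z$ in front of $D^2P$, the latter condition determines the coefficients of $t,t^2,\dots,t^k$ recursively. This polynomial depends smoothly on $(f,\kappa)$, and $(P_\kappa[f])_r=P_{\kappa r}[f_r]$. The operator $\cM$ lowers the degree of homogeneous polynomials by exactly one. Hence the differential of $P_0[\cdot]$ at $0$ maps $f$ to the polynomial solution of $\cM P=0$ with $P(0,\cdot)=f$. In particular,
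\begin{equation}\label{resid}
|\cN_\kappa(P_\kappa[f])(X)|\le C(\|f\|^2+\kappa)|X|^k .
\end{equation}

Now let $v\in\mathcal F$, let the origin be a free boundary point, and assume that $|h^\pm|\le\e/2$ and $\kappa\le\e^2$, with $\e$ small depending on $k$. We show by induction that, for a suitable $\varrho\le1/2$ and $r=1,\varrho,\varrho^2,\dots$, there is $P=P_\kappa[f]$ with $\|f\|\le C\e$ and
\begin{equation}\label{induct}
|h^\pm-P|\le\e\,r^{k+1/2}\quad\mbox{in }D_r .
\end{equation}
For $r=1$ we take $f=0$. Suppose that \eqref{induct} holds, and put $\e'=\e r^{k-1/2}$. Since the origin is a free boundary point, $|P(0)|\le\e'r$. Thus $\|P_r\|\le C\e$ and $v_r\in\mathcal F$. By \eqref{resid}, $|\cN_{\kappa r}(P_r)|\le C\e\e'$. So Step~2 applies to $v_r$ and provides a function $g$.

Let $\Pi$ be the Taylor polynomial of $g$ at the origin. It solves $\cM\Pi=0$, and Lemma~\ref{le.model} gives $\|\Pi\|\le C$ and $|g-\Pi|\le C\varrho^{k+1}$ in $D_\varrho$. Define $\tilde f$ by $\tilde f_r=f_r+\e'\Pi(0,\cdot)$. Then $P_{\kappa r}[\tilde f_r]=P_r+\e'\Pi+O(\e\e')$, whence
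$$
|h_r^\pm-P_{\kappa r}[\tilde f_r]|\le\e'\big(\eta+C\varrho^{k+1}+C\e\big)\le\e'\varrho^{k+1/2}\quad\mbox{in }D_\varrho ,
$$
provided we choose first $\varrho$, then $\eta$, and then $\e$ small enough. This is \eqref{induct} at the scale $\varrho r$.

The coefficients of degree $j\le k$ of $\tilde f-f$ are $O(\e r^{k+1/2-j})$. Summing these increments shows that the bound $\|f\|\le C\e$ is maintained, and that the polynomials converge. The limit $P=P_\kappa[f]$ satisfies $\|P\|\le C\e$ and
\begin{equation}\label{expansion}
|h^\pm-P|\le C\e\,r^{k+1/2}\quad\mbox{in }D_r,\qquad 0<r\le1 .
\end{equation}

\medskip

\noindent\textbf{Step 4. Conclusion.} If $\e_0$ is small, then after a translation and a dilation by $1/2$, Step~3 applies with $k=1$ at every free boundary point with $|t|,|y|<1/2$. By \eqref{expansion}, $h^+=h^-$ on $\{z=0\}$, and the free boundary is a $C^{1,1/2}$ graph close to $\{d=0\}$ in $C^1$. The affine function $P$ corresponds to a planar wave, because $\cN_\kappa(P)(0)=0$.

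Consequently, near each of these points, a rotation and a scaling \eqref{scale} reduce $v$ to a solution satisfying the hypotheses with an arbitrarily small $\e_0$. For any $k$, Step~3 then applies, with uniform constants, at all the free boundary points in a neighbourhood. As in Step~2, $h_r=h_r^\pm$ is smooth near $(0,0,1/2)$. There $h_r-P_r$ solves a uniformly parabolic linear equation with smooth coefficients, whose right-hand side is $O(r^k)$ together with its derivatives. Schauder estimates and \eqref{expansion} give
$$
|D^j(h-P)(0,0,z)|\le Cz^{k+1/2-j},\qquad j\le k .
$$
Since the base point is arbitrary, the derivatives of $h$ of order at most $k$ are bounded near $z=0$. As $k$ is arbitrary, $h$ is $C^\infty$ up to $z=0$. Hence the free boundary is smooth and $v$ is smooth up to it. Finally, \eqref{press} gives $\partial_tv=|\nabla v|^p$ on the free boundary, which is \eqref{darcy}. \qed

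\begin{corollary}\label{co.flat}
Let $v_n$ be pressures of solutions with $\kappa_n\to0$ which satisfy \eqref{A2} with a fixed $\theta$. Assume that $v_n$ converges locally uniformly in $\RR\times\RR^N$ to a planar wave whose free boundary contains the origin. Then there is $\rho>0$ such that, for all large $n$, every point of $B_\rho$ is regular for $v_n$.
\end{corollary}

\noindent\textbf{Proof.} After a rotation and a scaling, the limit is $d_+$. If $v_n(t,x)>0$ at a point of $E$ with $d\le-\e_0/2$, then $v_n(t+\e_0/2,x)\ge\theta\e_0/2$, although the limit vanishes there. This is impossible for large $n$. Hence the hypotheses of Proposition~\ref{pr.flat} are satisfied. \qed

\section{Proof of Theorem~\ref{th.partial}}\label{sec.sing}

\subsection{Entire solutions}

Capital letters $U$ and $V$ denote limit solutions and their pressures, and the notation of Section~\ref{sec.tools} is applied to $U$. The following inequality is a form of the estimate of Esteban and V\'azquez \cite{EV90}. We include a short proof for the class of solutions that we need.

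\begin{lemma}\label{le.AB}
Let $U$ be an entire solution with $\partial_tU\ge0$ and $|\nabla V|\le C$. Then $\partial_tV\ge|\nabla V|^p$ at all points where $\nabla U\ne0$.
\end{lemma}

\noindent\textbf{Proof.} Let $G$ be the supremum of $|\nabla V|^p-\partial_tV$ over these points. It is finite, and we assume for contradiction that $G>0$. Dilate $U$ about the points of a maximizing sequence, so that the pressure equals $1$ at the origin. The new pressures are at most $1+C|x|$ for $t\le0$, and their gradients at the origin are bounded away from zero. We obtain a limit, still denoted by $U$, which is smooth in a backward neighbourhood of the origin and satisfies $|\nabla V|^p-\partial_tV\le G$ there, with equality at the origin.

Let $a=|\nabla V(0,0)|$. By convexity, $|\nabla V|^p\ge pa^{p-1}|\nabla V|-(p-1)a^p$. Therefore
$$
\Phi=pa^{p-1}w-\partial_tU-\big((p-1)a^p+G\big)U^\gamma
$$
is nonpositive and vanishes at the origin, so $\cL\Phi\ge0$ there. On the other hand, \eqref{lin} and \eqref{lin2} give $\cL\Phi\le-\mu GU^{2\gamma-1}\big((p-1)a^p+G\big)<0$ at the origin. \qed

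\begin{lemma}\label{le.planar}
Let $u$ be an advancing solution near the free boundary point $(t_0,x_0)$. Assume that its arrival time is differentiable at $x_0$, with $\nabla T(x_0)\ne0$. Then there is a sequence of dilations of $u$, with centres tending to $(t_0,x_0)$ and ratios tending to $0$, which converges locally uniformly to a planar wave whose free boundary contains the origin.
\end{lemma}

\noindent\textbf{Proof.} After a rotation and a scaling, $\nabla T(x_0)=-e_N$. For small $r$ we have $u(t_0+2r,x_0-3re_N)=0$. By \eqref{A3}, $v\le Cr$ within distance $r$ of $(t_0,x_0)$. Hence a sequence of dilations centred at this point converges to an entire solution $U$, which is advancing with $K=0$.

By \eqref{A2} and the differentiability of $T$, we have $\{U>0\}=\{d>0\}$ and $V\ge\theta d$. By \eqref{A3}, applied with the zero $(t+d,x-2de_N)$, we have $V\le Cd_+$. The interior gradient estimate, after a dilation by $d$, then gives $|\nabla V|\le C$.

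Let $a=\sup_{\{d>0\}}V/d$. Take a maximizing sequence, and apply dilations with centres on $\{d=0\}$ which send its points to $X_1=(1,0)$. A limit $\tilde V$ satisfies $\tilde V\le ad_+$, with equality at $X_1$. At this point $\nabla\tilde V=ae_N$, $\partial_t\tilde V=a$ and $\Delta_p\tilde V\le0$. Lemma~\ref{le.AB} and \eqref{press} give $\Delta_p\tilde V\ge0$. Thus $a=a^p$, that is, $a=1$.

The nonnegative function $d-\tilde V$ is the difference of two solutions of \eqref{press}. Near each of its zeros in $\{d>0\}$ both have non-zero gradient, so it solves a uniformly parabolic linear equation there. By the strong maximum principle, $\tilde V=d_+$ for $t\le1$. The dilations of $\tilde V$ at the origin thus converge to $d_+$, and a diagonal argument ends the proof. \qed

\subsection{Porosity of the singular set}

Let $u$ be the solution of \eqref{eq}. We need a time scale adapted to each ball, because the speed of the front is not bounded from above. For $x_0\in\Omega_0$ and small $r$, put
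$$
t_0=T(x_0),\qquad \omega(r)=t_0-\min_{\overline B(x_0,r)}T .
$$
By Theorem~\ref{th.lip}, $\omega(r)\to0$ as $r\to0$. The solution vanishes in $B(x_0,r)$ at time $t_0-\omega(r)$ and is positive at $x_0$ after time $t_0$. Hence Lemma~\ref{le.dead} gives $\omega(r)\ge cr^p$.

We call $r$ a \emph{good scale} for $x_0$ if $\omega(16r)\le16^{2p}\omega(r)$. Since $\omega$ is non-decreasing and $\omega(r)\ge cr^p$, at least $n/2-C(x_0)$ of the scales $16^{-j}$, $1\le j\le n$, are good.

\begin{lemma}\label{le.hole}
There is $c_1=c_1(N,p)>0$ such that, for every $x_0\in\Omega_0$ and every sufficiently small good scale $r$, the ball $B(x_0,2r)$ contains a ball of radius $c_1r$ made of regular points.
\end{lemma}

\noindent\textbf{Proof.} Use \eqref{scale} to map $B(x_0,16r)$ onto $B_4$, and the time interval $[t_0-\omega(16r),\,t_0-\omega(r)/2]$ onto $[0,1]$. Put $c_2=16^{-2p}/2$. The new solution $\tilde u$ has the following properties:
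\begin{itemize}
\item it vanishes in $B_4$ for $t\le0$;
\item its arrival time is at most $1-c_2$ at some point of $\overline B_{1/4}$;
\item its arrival time at the origin is at least $1+c_2$.
\end{itemize}
By the last property and \eqref{harnack}, $\tilde u\le M(N,p)$ in $(-1,1)\times B_4$. By \eqref{BC}, $\partial_t\tilde u\ge-\tilde u$ if $r$ is small. Lemma~\ref{le.speed} and \eqref{harnack} now show that $\tilde u$ is advancing in $(-1,1)\times B_{1/2}$, with constants depending only on $N$ and $p$.

If the lemma were false, there would be a sequence $u_n$ of such solutions, with $\kappa_n\to0$, such that $B_{1/2}$ contains no ball of radius $1/n$ of regular points of $u_n$. A subsequence converges to an advancing solution $U$ in $(-1,1)\times B_{1/2}$. Its arrival time $T_U$, truncated at $1$, is Lipschitz by \eqref{A1}. It equals $1$ at the origin, and by \eqref{A2} it is smaller than $1$ somewhere. Hence there is a point where $T_U$ is differentiable and $\nabla T_U\neq0$. At such a point $T_U<1$.

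By Lemma~\ref{le.planar}, suitable dilations of $U$, with ratios $r_j\to0$, converge to a planar wave. Choose $n_j\ge j/r_j$ so large that the same dilations of $u_{n_j}$ have the same limit. By Corollary~\ref{co.flat}, $u_{n_j}$ has a ball of regular points of radius $\rho r_j>1/n_j$ for large $j$. This is a contradiction. \qed

\medskip

\noindent\textbf{Proof of Theorem~\ref{th.partial}.} There are $3^N$ shifted dyadic grids such that every small ball lies in a cube of comparable size belonging to one of them. Fix an integer $L=L(N,p)$, large in terms of $c_1$. Call a cube \emph{porous} if one of its descendants, $L$ generations below, does not meet $\Sigma$. By Lemma~\ref{le.hole} and the count of good scales, there is $\eta=\eta(N)>0$ with the following property. For each $x\in\Sigma$ and all large $n$, in one of the grids, at least $\eta n$ of the cubes of generations $1,\dots,n$ which contain $x$ are porous.

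Fix a grid and a cube of generation $0$. Consider its subcubes of generation $n+L$ which meet $\Sigma$ and have at least $\eta n$ porous ancestors in generations $1,\dots,n$. At least $\eta n/L$ of these ancestors have generations in the same class modulo $L$. Within one class, each porous ancestor removes a fraction $2^{-NL}$ of the remaining volume. The total volume of these subcubes is therefore at most $L(1-2^{-NL})^{\eta n/L}$. Their number is then at most $C2^{(N-\e_{N,p})n}$, for some $\e_{N,p}>0$.

Every point of $\Sigma$ lies in such a subcube for infinitely many $n$. Hence $\mathcal H^s(\Sigma)=0$ for all $s>N-\e_{N,p}$. \qed

\section{Proof of Theorem~\ref{th.large}}\label{sec.large}

Let $t_0=T(x_0)>t_*$, so that $|x_0|>R_0$. We choose coordinates with $e_N=-x_0/|x_0|$. We shall show that some blow-up of $u$ at $(t_0,x_0)$ is a planar wave.

\medskip

\noindent\textbf{Step 1. A cone of monotonicity.} Let $|e|=1$ and $\ell>R_0$. Comparing $u$ with its reflection across the hyperplane $\{x\cdot e=\ell\}$, as in \cite[Lemma~2.2]{ILV}, we get
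\begin{equation}\label{reflect}
e\cdot\nabla u(t,x)\le0\qquad\mbox{whenever }x\cdot e>R_0 .
\end{equation}
In particular, $u$ is non-increasing along rays in $\{|x|\ge R_0\}$. Moreover, there is $\theta_0>0$ such that $\partial_Nu\ge\theta_0|\nabla u|$ for $x$ near $x_0$.

\medskip

\noindent\textbf{Step 2. An upper bound for the speed.} In a neighbourhood of $\{t_0\}\times\overline B(0,R_0)$ we have $u\ge m>0$, and $|\partial_tu|\le L$ by \eqref{BC}. Take $\tau>0$ small, with $2L\tau\le m$, and put $t_1=t_0-\tau$. For $\lambda>1$ close to $1$, the function
$$
\tilde u(t,x)=\lambda^{-1/\mu}\,u\big(t_1+\lambda(t-t_1),\lambda x\big)
$$
solves the equation with $\kappa$ replaced by $\lambda\kappa$. It is therefore a subsolution. By Step~1, $\tilde u\le u$ at $t=t_1$ for $|x|\ge R_0$. For $|x|=R_0$ and $t_1\le t\le t_1+2\tau$,
$$
\tilde u\le\lambda^{-1}\big(u+2L\tau(\lambda-1)\big)\le u .
$$
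Both functions have bounded support, so $\tilde u\le u$ in $[t_1,t_1+2\tau]\times\{|x|\ge R_0\}$. Differentiating at $\lambda=1$ gives $(t-t_1)\partial_tu+x\cdot\nabla u\le u/\mu$. Together with Step~1, this yields
\begin{equation}\label{upper}
\partial_tu\le C_1(\partial_Nu+u)\qquad\mbox{near }(t_0,x_0).
\end{equation}

\medskip

\noindent\textbf{Step 3. The blow-up limits.} By \eqref{upper}, $u(t_0+s,x_0-C_1se_N)=0$ for small $s>0$. Hence \eqref{A3} gives $v\le Cr$ within distance $r$ of $(t_0,x_0)$. Let $\mathcal B$ be the set of limits of the dilations of $u$ centred at $(t_0,x_0)$, as the ratio tends to zero. This set is non-empty and compact. By a diagonal argument, it contains the blow-up limits at the origin of its own elements.

Each $U\in\mathcal B$ is an entire solution, advancing with $K=0$. Its arrival time $T_U$ is Lipschitz, $T_U(0)=0$, and
\begin{equation}\label{cone}
\partial_NU\ge\theta_0w,\qquad \theta w\le\partial_tU\le C_1\partial_NU .
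\end{equation}
Put $s=t-T_U(x)>0$. Then $V(t,x)\ge\theta s$ by \eqref{A2}. Also $V(t,x)\le Cs$, by \eqref{A3} applied with the zero $(t+s,x-2C_1se_N)$. We claim that
\begin{equation}\label{twosided}
c\le|\nabla V|\le C,\qquad |D^2U|\le C\,\frac wV\qquad\mbox{in }\{V>0\}.
\end{equation}
These bounds are invariant under dilations, so it suffices to prove them at a point where $V=1$. The upper bound for $|\nabla V|$ is the interior gradient estimate. The bound for $D^2U$ follows from the lower bound for $|\nabla V|$ and Schauder theory.

If the lower bound failed, compactness would produce an entire solution $U$ satisfying \eqref{cone} and
$$
V(0,0)=1,\qquad \nabla U(0,0)=0,\qquad U(t,0)=0\ \mbox{ for }t\le-1/\theta .
$$
Recall that $w^{(p-2)/2}\nabla U\in L^2_{\rm loc}(W^{1,2}_{\rm loc})$, see \cite[Chapter~VIII]{DB93}. By \eqref{cone}, $f=\partial_NU$ is comparable to $w$. It is thus a nonnegative continuous weak solution of an equation of porous medium type,
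$$
\partial_tf={\rm div}\big(f^{p-2}\hat A\,\nabla f\big)\quad\mbox{in }\RR\times\RR^N,
$$
where $\hat A$ is bounded, measurable and uniformly elliptic. The Harnack inequality for such equations \cite{DGV08}, \cite[Chapter~5]{DGV12} states that, if $f(t,x)>0$, then
$$
f(t,x)\le C\inf_{B(x,\rho)}f\big(t+cf(t,x)^{2-p}\rho^2,\cdot\big)\quad\mbox{for every }\rho>0 .
$$
Since $f(0,0)=0$, it follows that $f(t,0)=0$ for all $t<0$. Integrating the inequality $\partial_tU\le C_1f$ in time, we get $U(0,0)=0$. This contradiction proves \eqref{twosided}.

In particular, each $U\in\mathcal B$ is smooth in its positivity set, and Lemma~\ref{le.AB} applies to it.

\medskip

\noindent\textbf{Step 4. An extremal limit.} For $U\in\mathcal B$, let $S(U)\in[\theta,C_1]$ be the largest number such that $\partial_tU\ge S(U)\,w$. This functional is upper semicontinuous. We fix $U\in\mathcal B$ at which it attains its maximum $S$, and put
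$$
\psi=\partial_tU-Sw\ge0 .
$$
We claim that $\psi$ vanishes somewhere in $\{U>0\}$. Assume that it does not. For small $r,\delta>0$ define
$$
q=r^2-2(t^2+|x|^2),\qquad \eta=S+\delta(V+q),\qquad O=\{|t|<r,\ |x|<r,\ 0<V<r^2\}.
$$
We have
$$
\cL(\eta w)=\eta\,\cL w+\delta\big(w\,\cL V-2A\nabla V\cdot\nabla w\big)+\delta\big(w\,\cL q-2A\nabla q\cdot\nabla w\big).
$$
In $O$, the bounds \eqref{twosided} give $w^{p-2}\le CV\le Cr^2$, $|\bb|\le C$ and $|A\nabla w|\le Cw$. The last bracket is therefore at most $Crw$. For the first bracket, \eqref{split} gives
$$
A\nabla V\cdot\nabla w=|\nabla V|\big(\partial_tU-w^{p-2}\tr H\big)=w\,\partial_tV-|\nabla V|w^{p-2}\tr H .
$$
By \eqref{lin2}, Lemma~\ref{le.AB} and \eqref{twosided},
$$
w\,\cL V-2A\nabla V\cdot\nabla w=w\big(|\nabla V|^p-p\,\partial_tV\big)+2|\nabla V|w^{p-2}\tr H\le-cw+Cw^{p-2}|H| .
$$
Finally $\eta\,\cL w\le-\frac S2w^{p-3}|H|^2$, which absorbs $C\delta w^{p-2}|H|$ at the cost of $C\delta^2w^{p-1}$. Altogether,
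$$
\cL(\eta w-\partial_tU)\le\delta w\,(-c+Cr+C\delta)<0\quad\mbox{in }O,
$$
if we fix $r$ small and then take $\delta$ small.

We now examine $\Phi=\eta w-\partial_tU=\delta(V+q)w-\psi$ on $\partial O$. Where $|t|=r$ or $|x|=r$, we have $V+q\le0$ and hence $\Phi\le0$. On the compact part where $V=r^2$, the function $\psi$ has a positive minimum, so $\Phi\le0$ after decreasing $\delta$. As $V\to0$, we have $\Phi\le2\delta r^2w\to0$. The maximum principle gives $\Phi\le0$ in $O$.

Thus $\partial_tU\ge(S+\delta r^2/2)\,w$ near the origin. Any blow-up limit of $U$ at the origin belongs to $\mathcal B$ and inherits this inequality. This contradicts the maximality of $S$ and proves the claim.

\medskip

\noindent\textbf{Step 5. The extremal limit is a planar wave.} Let $\psi$ vanish at a point of $\{U>0\}$, at time $t_2$. By \eqref{lin},
$$
\cL\psi\ge Sw^{p-3}|H|^2\ge0 .
$$
The sets $\{U(t)>0\}$ are Lipschitz epigraphs and increase with $t$. By the strong maximum principle, $\psi=0$ in $\{U>0,\ t\le t_2\}$. Then $H=0$ there, so $\nu$ does not depend on $x$ and the positivity sets are half-spaces. Since they are nested, $\nu$ does not depend on $t$ either. The identity $\psi=0$ now gives $U=F(\nu\cdot x+St)$ for $t\le t_2$. Integrating the equation from the front yields $(F')^{p-1}=SF$. Hence $U$ coincides with a planar wave $\tilde U$ for $t\le t_2$.

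The same is true for $t>t_2$. Indeed, $\mathsf a=(|\nabla U|+|\nabla\tilde U|)^{p-2}\le C(1+|x|)$ on bounded time intervals. Test the difference of the equations with $(U-\tilde U)\chi^2$, where $\chi=(1+|x|^2)^{-k}$ and $k$ is large. We obtain
$$
\frac d{dt}\int(U-\tilde U)^2\chi^2\le C\int\mathsf a\,(U-\tilde U)^2|\nabla\chi|^2\le C\int(U-\tilde U)^2\chi^2,
$$
and Gronwall's lemma gives $U=\tilde U$.

\medskip

\noindent\textbf{Step 6. Conclusion.} Since $\mathcal B$ contains a planar wave, Corollary~\ref{co.flat} shows that $x_0$ is regular. Inequality \eqref{reflect} holds for all unit vectors $e$ near $x_0/|x_0|$, and $\nabla v(t_0,x_0)\ne0$. Hence $x_0\cdot\nabla v(t_0,x_0)<0$, that is, $x_0\cdot\nabla T(x_0)>0$. By Step~1, $\cP(t)$ is star-shaped for $t>t_*$. The implicit function theorem, applied to the equation $T(R\omega)=t$, provides the function $R$. \qed

\appendix
\section*{Appendix. The linear model equation}
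\setcounter{section}{1}\setcounter{theorem}{0}\setcounter{equation}{0}

Estimates of the following type are known, see \cite{DH98,Koch}. We give a direct proof, because no boundary condition is available at $z=0$ in Section~\ref{sec.flat}.

\begin{lemma}\label{le.model}
Let $\cM$ be the operator \eqref{model}, and let $g$ be a classical solution of $\cM g=0$ in the interior of $D_1$, with $|g|\le1$. Then $g$ extends smoothly to $z=0$ in $D_{3/4}$, and $\|g\|_{C^k(D_{3/4})}\le C(k,N,p)$ for every $k$.
\end{lemma}

\noindent\textbf{Proof.} After mollifying in $(t,y)$, we may assume that every derivative $f$ of $g$ with respect to these variables is bounded. It suffices to prove estimates which do not depend on the mollification. With $\sigma=1/\mu>1$, the equation for $f$ reads
$$
\partial_z(z^\sigma\partial_zf)=z^{\sigma-1}F,\qquad F=\frac{\partial_tf-\mu z\Delta_yf}{p-2}.
$$
Hence $z^\sigma\partial_zf$ has a limit as $z\to0$. The limit is zero, because $f$ is bounded and $\sigma>1$. Therefore
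$$
\partial_zf(t,y,z)=\int_0^1s^{\sigma-1}F(t,y,sz)\,ds .
$$
By induction, $g$ is smooth up to $z=0$, and each of its derivatives is controlled by finitely many derivatives in $(t,y)$.

Let $f$ be such a derivative, of order $j$. Put $m(r)=\sup_{D_r}|f|$, and let $3/4\le r<r+\rho\le7/8$ and $\delta=\rho^2/(4N+2)$. The equation is invariant under dilations of $(t,y,z)$ and is uniformly parabolic where $z$ is of order one. Hence $|f|\le C\delta^{-j}$ in $D_{7/8}\cap\{z\ge\delta\}$.

For $|t_0|,|y_0|<r$, let $\beta$ be given by \eqref{beta}. In the box
$$
\{|t-t_0|^2+|y-y_0|^2\le\rho^2,\ 0\le z\le\delta\}
$$
we compare $\pm f$ with the strict supersolution $C\delta^{-j}+m(r+\rho)\rho^{-2}\beta$. The inequality holds on the sides and on the top. No condition is needed at $z=0$: at a maximum of the difference located there, $\partial_t=0$ and $\partial_z\le0$, so that $\cM\ge0$. Evaluating at $(t_0,y_0,z)$, we obtain
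$$
m(r)\le\frac12\,m(r+\rho)+C\rho^{-2j}.
$$
Iterating this inequality, with increments $\rho$ which decrease geometrically and slowly enough, gives $m(3/4)\le C(j,N,p)$. \qed

\end{document}
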